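\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\partial}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\CC}{\mathcal C}
\newcommand{\UU}{\mathcal U}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up rates for the critical heat equation]{Classification of type II blow-up rates for the three dimensional energy critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite time blow-up for
\[
u_t=\Delta u+u^5\quad\text{in }\R^3\times(0,T).
\]
We prove that for every radial type II solution with bounded initial data there is a positive integer $k$ such that $(T-t)^k\|u(\cdot,t)\|_{L^\infty}$ converges to a positive constant. No energy bound is assumed. Thus the rates predicted by Filippas, Herrero and Vel\'azquez, and constructed by del Pino, Musso, Wei, Zhang and Zhou, are the only ones. We prove the same law, without any symmetry, for every blow-up that is bounded in the energy space and concentrates less than two bubbles.
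\end{abstract}
\maketitle

\section{Introduction}

A basic question about the Fujita equation
\[
u_t=\Delta u+|u|^{p-1}u\quad\text{in }\R^n\times(0,T),\qquad u(\cdot,0)=u_0\in L^\infty(\R^n),
\]
is how fast a solution can grow when its maximal existence time $T$ is finite. The blow-up is of \emph{type I} if $(T-t)^{\frac1{p-1}}\|u(\cdot,t)\|_{L^\infty}$ stays bounded, as it does for spatially constant solutions, and of \emph{type II} otherwise.

Below the Sobolev exponent $p_S=\frac{n+2}{n-2}$ only type I occurs \cite{gk2,gms}. Above the Joseph--Lundgren exponent, Herrero and Vel\'azquez \cite{hv} found type II solutions with a discrete family of rates. Mizoguchi \cite{mi} showed, under additional assumptions on the data, that nonnegative radial solutions have no other type II rates. For $p=p_S$, type II blow-up is excluded for positive radial solutions \cite{fhv,mm}, and for nonnegative solutions when $n\ge7$ \cite{ww}.

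For $p=p_S$ and $3\le n\le6$, Filippas, Herrero and Vel\'azquez \cite{fhv} predicted sign-changing type II solutions by matched asymptotics. Rigorous examples are due to Schweyer \cite{sc} for $n=4$, to del Pino, Musso and Wei \cite{dmw} and Harada \cite{ha1} for $n=5$, and to Harada \cite{ha2} for $n=6$. For the three dimensional problem
\begin{equation}\label{F}
u_t=\Delta u+u^5\quad\text{in }\R^3\times(0,T),\qquad u(\cdot,0)=u_0,
\end{equation}
the predicted rates are
\begin{equation}\label{rates}
\|u(\cdot,t)\|_{L^\infty}\sim (T-t)^{-k},\qquad k=1,2,\dots
\end{equation}
The main theorem of del Pino, Musso, Wei, Zhang and Zhou \cite{dmwzz} provides, for each $k$, a radial solution with this rate.

Less is known in the converse direction. For radial solutions that are bounded in $\dot H^1$, Aryan \cite{ar} proved the decomposition into bubbles. In this class there is no finite time blow-up when $n\ge7$, by K.~Kim and Merle \cite{km}, or when $n=6$, by Jeong and T.~Kim \cite{jk}. The result closest to ours is that of T.~Kim \cite{k}. He showed that for $n=3,4,5$ such a blow-up has exactly one bubble, and he left the law of its scale open. Without symmetry, the dynamics near one or several bubbles has been studied for $n\ge7$ in \cite{cmr,km2}.

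In this paper we show that the list \eqref{rates} is complete. Let
\[
w(y)=\frac{3^{1/4}}{(1+|y|^2)^{1/2}},\qquad
U_{\mu,\xi}(x)=\mu^{-\frac12}w\Big(\frac{x-\xi}{\mu}\Big)=\frac{q}{(\mu^2+|x-\xi|^2)^{1/2}},\qquad q=3^{\frac14}\mu^{\frac12},
\]
and let $\mathcal H_k$ be the even polynomial solution of the one dimensional heat equation with $\mathcal H_k(0,t)=(T-t)^k$:
\[
\mathcal H_k(r,t)=\sum_{j=0}^k\frac{(-1)^jk!}{(k-j)!\,(2j)!}\,r^{2j}(T-t)^{k-j}.
\]

\begin{theorem}\label{teo1}
Let $u_0\in L^\infty(\R^3)$ be radial, and suppose that the solution of \eqref{F} has type II blow-up at time $T$. Then there exist an integer $k\ge1$ and $\ell>0$ such that
\begin{equation}\label{law}
\|u(\cdot,t)\|_{L^\infty}=\frac{\sqrt3}{\ell}\,(T-t)^{-k}\big(1+O((T-t)^{1/4})\big).
\end{equation}
Moreover, after replacing $u$ by $-u$ if necessary, there is a scale $\mu(t)$ with
\begin{equation}\label{qlaw}
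q(t)=3^{\frac14}\mu(t)^{\frac12}=\ell\,(T-t)^k+O\big((T-t)^{k+\frac14}\big)
\end{equation}
such that, near $(x,t)=(0,T)$, the function $u-U_{\mu(t),0}$ is bounded and
\begin{equation}\label{profile}
q(t)+|x|\,(u-U_{\mu(t),0})=\ell\,\mathcal H_k(|x|,t)+O\big((|x|+\sqrt{T-t})^{2k+\frac12}\big).
\end{equation}
In particular, $u(x,T)=\ell\,\frac{(-1)^kk!}{(2k)!}\,|x|^{2k-1}\big(1+O(|x|^{1/2})\big)$ as $x\to0$.
\end{theorem}

Together with the existence theorem of \cite{dmwzz}, which our proofs do not use, this says that the radial type II rates are exactly \eqref{rates}. Since $\mathcal H_k$ is a rescaled Hermite polynomial, \eqref{profile} is the outer profile of \cite{fhv,dmwzz}. We assume no decay of $u_0$ and no energy bound, and $u$ may blow up away from the origin as well. In dimension six, by contrast, type II blow-up with unbounded $\dot H^1$ norm does occur \cite{ha2}.

The law \eqref{law} does not depend on radial symmetry.

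\begin{theorem}\label{teo2}
Let $u_0\in\dot H^1(\R^3)\cap L^\infty(\R^3)$, and suppose that the solution of \eqref{F} blows up at time $T$. Assume that, for some $K>0$,
\begin{equation}\label{onebubble}
\sup_{t<T}\int_{\R^3}u^6\,dx<\infty,\qquad \limsup_{t\to T}\int_{\{|u|>K\}}u^6\,dx<2\int_{\R^3}w^6\,dy .
\end{equation}
Then \eqref{law} holds for some integer $k\ge1$ and some $\ell>0$. After replacing $u$ by $-u$ if necessary, $u-U_{\mu(t),\xi(t)}$ is bounded in $\R^3$ as $t\to T$, where $\mu$ satisfies \eqref{qlaw} and $\xi(t)=\xi_*+O((T-t)^{k+\frac12})$ for some $\xi_*\in\R^3$. Moreover, $u_0$ changes sign.
\end{theorem}

Condition \eqref{onebubble} holds, with $K$ large, for every one-bubble blow-up in the energy space, that is, whenever $u(\cdot,t)\mp U_{\mu(t),\xi(t)}$ converges in $\dot H^1$. We do not treat nonradial solutions with two or more bubbles.

The proof has three steps. First we show that $u_t$ stays bounded in $L^2$ up to the blow-up time, locally in the radial case. We use modulation and energy dissipation in the spirit of \cite{cmr,km,k}, but no decomposition theorem. The main point is the inequality \eqref{trace}, which handles the zero mode of the linearized operator that is not in $L^2$.

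Second, we show that $q(t)$ is the boundary value of a solution of the heat equation on a half line, with Neumann condition and lower order errors. This is a local counterpart of the nonlocal equation for the scaling parameter in \cite{dmwzz}. It implies that $q$ either satisfies \eqref{qlaw} or vanishes to infinite order at $T$.

Third, we exclude vanishing to infinite order. In the radial case we use a nonlinear version of the frequency function of Poon \cite{po}. Without symmetry this is not enough, because $q$ could be flat while $u$ is not. We then continue the regular part of $u$ to complex times and exploit the sign of $q$, as in Pringsheim's theorem on power series with positive coefficients.

Sections \ref{s:lin}--\ref{s:red} are common to both theorems, which are proved in Sections \ref{s:rad} and \ref{s:non}.

\section{Linear theories}\label{s:lin}

From now on the dimension is three and
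\[
s=T-t,\qquad S=\int w^6,\qquad \jy=(1+|y|^2)^{1/2}.
\]
We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $\lesssim$ for an inequality up to a constant that may depend on the solution but not on $t$. We fix a smooth radial cut-off $0\le\eta\le1$ with $\eta=1$ in $B_1$ and $\eta=0$ outside $B_2$. The space
\[
X=\{\phi\in L^6(\R^3):\ \nabla\phi,\ \nabla^2\phi\in L^2(\R^3)\}
\]
is a Banach algebra of continuous functions vanishing at infinity. The two lemmas of this section are proved in the Appendix.

\subsection{Linear theory for the inner problem}

Let $L=\Delta+5w^4$, $Z_0=-(y\cdot\nabla w+\frac w2)$ and $Z_j=-\pp_jw$ for $j=1,2,3$. It is known \cite{be} that the kernel of $L$ in $\dot H^1$ is spanned by $Z_0,\dots,Z_3$, and that $-L$ has Morse index one. Let $e_0$ be the positive eigenvalue of $L$. Its eigenfunction $Z_-$ decays exponentially, and we take $\|Z_-\|_2=1$. The form
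\[
Q(v)=\int\big(|\nabla v|^2-5w^4v^2\big)+2e_0\Big(\int vZ_-\Big)^2
\]
is then nonnegative on $\dot H^1$ and vanishes exactly on the span of the $Z_j$.

\begin{lemma}\label{l:inner}
\textup{(a)} If $\phi\in X$ and $\int\phi\,\eta Z_j=0$ for $j=0,\dots,3$, then
\begin{equation}\label{coer}
\|\nabla^2\phi\|_2+\|\jy^{-1/2}\phi\|_\infty\lesssim\|L\phi\|_2 .
\end{equation}
\textup{(b)} For all $v\in H^1(\R^3)$ and $R\ge1$,
\begin{equation}\label{trace}
\int\jy^{-5/2}v^2\lesssim R\,Q(v)+R^{-1}\|v\|_2^2+\sum_{j=1}^3\Big(\int vZ_j\Big)^2 .
\end{equation}
\end{lemma}

\subsection{Linear theory for the outer problem}

In $\R^d\times\R$, with $d=1$ or $3$, let $\CC_\rho=B_\rho\times(T-\rho^2,T)$. For $p\in\{2,\infty\}$ put
\[
\|f\|_{p,\rho}=\rho^{-d/p}\sup_{T-\rho^2<t<T}\|f(\cdot,t)\|_{L^p(B_\rho)}.
\]
The next lemma is a pointwise Schauder estimate, obtained by the usual Campanato iteration.

\begin{lemma}\label{l:outer}
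Let $b>0$, $b\notin\Z$. Let $f_t-\Delta f=F$ in $\CC_{\rho_0}$, with $\|f\|_{p,\rho_0}<\infty$. Suppose that for $\rho\le\rho_0$ the Duhamel integral $f_\rho$ of $F\mathbf 1_{\CC_\rho}$ satisfies $\|f_\rho\|_{p,\rho}\lesssim\rho^b$. Then there is a polynomial solution $P$ of the heat equation with $\|f-P\|_{p,\rho}\lesssim\rho^b$ for $\rho\le\rho_0$. If $f$ is even in $x$, so is $P$.
\end{lemma}

\section{First approximation}\label{s:first}

In Sections \ref{s:first}--\ref{s:red}, $u$ is an unbounded smooth solution of
\begin{equation}\label{forced}
u_t=\Delta u+u^5+g\quad\text{in }\R^3\times[t_0,T),\qquad \int_{t_0}^T\|u_t\|_2^2\,dt<\infty,
\end{equation}
with $u\in C^1([t_0,T);X)$ and $u_t\in C^1([t_0,T);H^2)$. We increase $t_0$ when convenient. We assume one of the following.
\begin{itemize}
\item[(R)] $u$ is radial and supported in a fixed ball, and $g$, $g_t$ are bounded and supported in a fixed annulus that does not contain the origin.
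\item[(N)] $g=0$ and $u$ satisfies the hypotheses of Theorem \ref{teo2}.
\end{itemize}
In case (N) the regularity is standard. The integral in \eqref{forced} is finite because the energy $\int(\frac12|\nabla u|^2-\frac16u^6)$ is bounded below, and $\|\nabla u\|_2$ is bounded because the energy decreases.

With $A_0=1+\sup_t(\|g\|_2+\|g_t\|_2)$, define
\[
A(t)=\big(A_0^2+\|u_t\|_2^2\big)^{1/2}.
\]
Then $A\ge1$, $\int^TA^2\,dt<\infty$ and $\|\Delta u+u^5\|_2\le2A$.

\subsection{A radial estimate}

\begin{lemma}\label{l:ode}
Let $v\in C^2(B_R)$ be radial, with $R\le\infty$, $v(0)\ge0$ and $\|\Delta v+v^5\|_{L^2(B_R)}\le2A$. Define $\nu\in(0,\infty]$ by $U_{\nu,0}(0)=v(0)$, where $U_{\infty,0}=0$. Then, with an absolute constant,
\[
|v-U_{\nu,0}|\lesssim\min\{A|x|^{1/2},A^{1/2}\}\quad\text{in }B_R.
\]
\end{lemma}

\begin{proof}
Let $f=\Delta v+v^5$, $\psi=v-U_{\nu,0}$ and $r=|x|$. Since $\psi(0)=0$, integrating the equation for $(r\psi)''$ twice gives
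\[
|\psi(r)|\lesssim Ar^{1/2}+\int_0^r\big(U_{\nu,0}^4+\psi^4\big)|\psi|\,r'\,dr' .
\]
We have $\int_0^\infty U_{\nu,0}^4\,r\,dr\le\frac32$. By Gronwall's inequality, $|\psi|\le C_1Ar^{1/2}$ as long as $\int_0^r\psi^4r'dr'\le1$. Hence this bound holds for $r\le(C_1A)^{-1}$.

Next, $h(\tau)=r^{1/2}v(r)$, with $r=e^\tau$, solves $h''-\frac14h+h^5=r^{5/2}f$. The quantity $E=1+\frac12h'^2-\frac18h^2+\frac16h^6$ is comparable to $1+h'^2+h^6$ and tends to $1$ as $r\to0$. Also $|(E^{1/2})'|\lesssim r^{5/2}|f|$. Therefore
\[
|h|^3\lesssim E^{1/2}\lesssim1+\int_0^r|f|\,r'^{3/2}dr'\lesssim1+Ar.
\]
For $r\ge(C_1A)^{-1}$ this gives $|v|\lesssim A^{1/2}$, and there $U_{\nu,0}\lesssim r^{-1/2}\lesssim A^{1/2}$ too.
\end{proof}

\subsection{The decomposition}

\begin{lemma}\label{l:dec}
There is $\epsilon_0>0$ such that, at every time at which $A<\epsilon_0\|u\|_\infty^2$,
\begin{equation}\label{dec}
\pm u=U_{\mu,\xi}+\phi,\qquad \int\phi(\xi+\mu y)\,\eta Z_j\,dy=0\quad(0\le j\le3),
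\end{equation}
with
\begin{equation}\label{phiA}
|\phi(x)|\lesssim\min\{A(\mu+|x-\xi|)^{1/2},\,A^{1/2}\}.
\end{equation}
On this open set of times the sign is locally constant, $\mu$ and $\xi$ are $C^1$, and $\mu$ is comparable to $\|u\|_\infty^{-2}$. In case \textup{(R)}, $\xi=0$.
\end{lemma}

\begin{proof}
The matrix $(\int\eta Z_iZ_j)$ is diagonal and invertible. By the implicit function theorem, if $\delta=\|v-w\|_{L^\infty(B_3)}$ is small, there is a unique $(\mu,\xi)$ near $(1,0)$ for which $v-U_{\mu,\xi}$ satisfies the orthogonality conditions. It is a $C^1$ function of $v$ and lies within $O(\delta)$ of $(1,0)$. If \eqref{phiA} holds and $\epsilon_0$ is small, then $\|\phi\|_\infty\ll\|u\|_\infty$. So the parameters are unique, and the assertions after \eqref{phiA} follow. It remains to prove existence.

\emph{Case \textup{(R)}.} Apply Lemma \ref{l:ode} to $\pm u$. We have $A\nu\lesssim\epsilon_0$, and after rescaling by $\nu$ we may take $\delta\lesssim A\nu$. Thus $\xi=0$, $|\mu/\nu-1|\lesssim A\nu$ and $|U_{\mu,0}-U_{\nu,0}|\lesssim A\nu^{1/2}$. This gives \eqref{phiA}.

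\emph{Case \textup{(N)}.} It suffices to consider a sequence of times along which $A/\|u\|_\infty^2\to0$, and to prove \eqref{dec}--\eqref{phiA} along a subsequence. These times tend to $T$. Translate, rescale and change sign to obtain functions $u_n$ with $u_n(0)=\|u_n\|_\infty=w(0)$. Then $\|\Delta u_n+u_n^5\|_2\le2A_n\to0$, and the level $K$ becomes $K_n\le KA_n^{1/2}$.

A subsequence converges locally uniformly to a solution $v\in L^6\cap L^\infty$ of $\Delta v+v^5=0$. Such a solution lies in $\dot H^1$. By the sharp Sobolev inequality, each of $v^+$ and $v^-$ is either zero or has $\int(v^\pm)^6\ge S$. By \eqref{onebubble} and Fatou's lemma, $\int v^6<2S$, so $v>0$. All positive solutions are of the form $U_{\mu,\xi}$ \cite{cgs}, so $v=w$.

After adjusting the parameters, $u_n=w+\phi_n$, where $\phi_n$ satisfies the orthogonality conditions, is bounded in $L^6\cap L^\infty$, and tends to zero locally uniformly. Let $m_n=\|\phi_n\|_\infty$ and let $D_n$ be the left side of \eqref{coer} for $\phi_n$. Then
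\[
D_n\lesssim A_n+\|w^3\phi_n^2\|_2+\|\phi_n^5\|_2\lesssim A_n+D_n\|w^3\jy^{1/2}\phi_n\|_2+m_n^2 .
\]
The factor multiplying $D_n$ tends to zero by dominated convergence. So $D_n\lesssim A_n+m_n^2$, and \eqref{phiA} follows once we show $m_n^2\lesssim A_n$.

Suppose instead that $m_n^2/A_n\to\infty$, and let $|\phi_n(y_n)|=m_n$. The functions $m_n^{-1}\phi_n(y_n+m_n^{-2}y)$ are bounded by $1$, bounded in $L^6$, and have Hessians bounded in $L^2$. A subsequence converges locally uniformly to some $\tilde\phi\ne0$. Along a subsequence, either $m_n\to0$, or $m_n\gtrsim1$ and $|y_n|\to\infty$. In both cases the same rescaling of $w$ tends to zero locally uniformly outside at most one point. Hence $\Delta\tilde\phi+\tilde\phi^5=0$ outside that point, and so everywhere, which gives $\int\tilde\phi^6\ge S$.

Compact sets avoiding that point correspond to sets that escape to infinity in the original variable, and $K_n/m_n\to0$. It follows that $\liminf\int_{\{|u_n|>K_n\}}u_n^6\ge2S$, contrary to \eqref{onebubble}.
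\end{proof}

\section{Estimate of the time derivative}\label{s:ut}

We write $U=U_{\mu(t),\xi(t)}$.

\begin{prop}\label{p:ut}
After a translation and a change of sign, $u=U+\phi$ as in \eqref{dec} for all $t$ close to $T$, and $\mu(t)\to0$, $\xi(t)\to0$ as $t\to T$. Moreover,
\begin{equation}\label{bounds}
\|u_t\|_2+\|\phi\|_X+|\dot\mu|+|\dot\xi|\lesssim1,\qquad|\phi|\lesssim\min\{1,(\mu+|x-\xi|)^{1/2}\},
\end{equation}
and there is a function $\beta\ge1$ in $L^2(t_0,T)$ such that
\begin{equation}\label{beta}
|\dot\xi|\lesssim q\beta,\qquad\Big|\int U^5\phi\,dx\Big|\lesssim\mu^{3/2}\beta .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Differential inequalities.} Consider a time at which Lemma \ref{l:dec} applies, say with the plus sign. Put $\theta=\mu A$, which is comparable to $A/\|u\|_\infty^2$ and is small. With $x=\xi+\mu y$, let
\[
v(y)=\mu^{5/2}u_t(x),\qquad\tilde\phi(y)=\mu^{1/2}\phi(x),\qquad\tilde g(y)=\mu^{5/2}g(x).
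\]
Then $\|v\|_2\le\theta$, $|\tilde\phi|\lesssim\min\{\theta\jy^{1/2},\theta^{1/2}\}$, and
\begin{equation}\label{inner}
L\tilde\phi=v-\tilde g-\mathcal N,\qquad|\mathcal N|\lesssim w^3\tilde\phi^2+|\tilde\phi|^5 .
\end{equation}
Differentiating the orthogonality conditions gives, for $p=\mu(\dot\mu,\dot\xi)$, the relations $p_j\int\eta Z_j^2=\int v\,\eta Z_j+O(\theta|p|)$. Hence
\begin{equation}\label{mod}
\mu(|\dot\mu|+|\dot\xi|)\lesssim\|v\|_{L^2(B_2)},\qquad\text{and so}\qquad|\dot\mu|+|\dot\xi|\lesssim A .
\end{equation}

Let $j\in\{1,2,3\}$. In case (R), $\int vZ_j=0$ by symmetry. In case (N), \eqref{inner} gives $\int vZ_j=\int\mathcal NZ_j$, and
\[
\int|\mathcal NZ_j|\lesssim\theta^2+\theta^5\int_{|y|<1/\theta}\jy^{1/2}+\|\tilde\phi\|_6^5\,\big\||y|^{-2}\big\|_{L^6(|y|>1/\theta)}\lesssim\theta^{3/2}.
\]
In both cases \eqref{trace} yields
\begin{equation}\label{trace2}
\int\jy^{-5/2}v^2\lesssim R\,Q(v)+R^{-1}\theta^2+\theta^3\qquad(R\ge1).
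\end{equation}

The function $u_t$ solves $(u_t)_t=\Delta u_t+5u^4u_t+g_t$. In the variable $y$ its potential is $5w^4+\mathcal V$, where
\[
|\mathcal V|\lesssim w^3|\tilde\phi|+\tilde\phi^4\lesssim\theta\jy^{-5/2}+\theta^2.
\]
Taking $R=c/\theta$ in \eqref{trace2}, with $c$ a small constant, we get $\int|\mathcal V|v^2\le\frac12Q(v)+C\theta^4$. Let
\[
\alpha(t)=\mu^{-1}\int vZ_-\,dy=\int u_t\,\mu^{-3/2}Z_-\Big(\frac{x-\xi}\mu\Big)dx,\qquad|\alpha|\le A .
\]
Testing the equation for $u_t$ with $u_t$ gives
\begin{equation}\label{dA}
\frac d{dt}A^2\le-\mu^{-4}Q(v)+4e_0\mu^{-2}\alpha^2+CA^4 .
\end{equation}
Testing it with the rescaled $Z_-$ and using \eqref{mod} gives $\dot\alpha=e_0\mu^{-2}\alpha+O(A^2/\mu)$. Therefore
\begin{equation}\label{dalpha}
\frac d{dt}\alpha^2\ge e_0\mu^{-2}\alpha^2-CA^4 .
\end{equation}

\emph{Step 2. The decomposition persists.} Since $u$ is unbounded, the maximum principle gives $\int^T\|u\|_\infty^4dt=\infty$. As $\int^TA^2dt<\infty$, the ratio $A/\|u\|_\infty^2$ tends to zero along some sequence $t_n\to T$. By \eqref{mod} and \eqref{dA}, $\frac d{dt}\theta^2\lesssim A^2$ wherever Lemma \ref{l:dec} applies. Starting at $t_n$ with $n$ large, a continuity argument shows that the lemma applies on all of $[t_n,T)$ and that $\theta\to0$. In particular $\mu\to0$ and $\int^T\mu^{-2}dt=\infty$.

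\emph{Step 3. The unstable mode.} By \eqref{dA} and \eqref{dalpha},
\[
\frac d{dt}\Big(\alpha^2-\frac{A^2}8\Big)\ge\frac{e_0}2\mu^{-2}\alpha^2-CA^4 .
\]
The right side is positive if $\alpha^2\ge A^2/8$ and $\theta$ is small. So if $\alpha^2\ge A^2/8$ at one time close to $T$, this remains true up to $T$. Then \eqref{dalpha} and \eqref{mod} give $\frac d{dt}\log(\mu^2\alpha^2)\ge\frac{e_0}2\mu^{-2}$. This is impossible because $\mu|\alpha|\le\theta$.

Hence $F=A^2-4\alpha^2\ge A^2/2$ near $T$, and
\[
\dot F\le-\mu^{-4}Q(v)+CA^2F .
\]
Since $A^2$ is integrable, $A$ is bounded and $\beta=(1+\mu^{-4}Q(v))^{1/2}$ belongs to $L^2(t_0,T)$.

\emph{Step 4. Conclusion.} The bounds on $\dot\mu$, $\dot\xi$ and $|\phi|$ follow from \eqref{mod} and \eqref{phiA}. In particular $\xi(t)$ converges, and we move its limit to the origin. In both cases (R) and (N), $\|\phi\|_6\lesssim1$. Thus
\[
\|\Delta\phi\|_2\lesssim1+\|U^4\phi\|_2+\|\phi^5\|_2\lesssim1.
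\]
The bound for $\|\nabla\phi\|_2$ follows from that for $\|\nabla u\|_2$ in case (N). In case (R) it holds because $\|\nabla\phi\|_6\lesssim1$ and $\phi=-U$ outside a fixed ball.

Now take $R=1/\mu$ in \eqref{trace2}. This gives $\int\jy^{-5/2}v^2\lesssim\mu^3\beta^2$, so $|\dot\xi|\lesssim\mu^{1/2}\beta$ by \eqref{mod}. Finally, $w-2Z_0=O(\jy^{-3})$ and $L(w-2Z_0)=4w^5$. Hence
\[
4\int U^5\phi\,dx=\int(v-\tilde g-\mathcal N)(w-2Z_0)\,dy=O(\mu^{3/2}\beta)+O(\mu^2).
\]
Here we used $\|\tilde g\|_6\lesssim\mu^2$ and $|\mathcal N|\lesssim\mu^2(\jy^{-2}+|\tilde\phi|)$.
\end{proof}

\section{The reduced equation for $q(t)$}\label{s:red}

Call $a\ge\frac12$ \emph{admissible} if $q=O(s^a)$. Since $\mu\lesssim s$, the value $\frac12$ is admissible. For admissible $a$, \eqref{beta} gives
\begin{equation}\label{xi}
|\xi(t)|\lesssim s^{a+\frac12}.
\end{equation}
We call $q$ \emph{flat} if every $a\ge\frac12$ is admissible. All radii $\rho$ below are small, so that $g$ vanishes in the cylinders considered.

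\subsection{Expansion of the remainder}

\begin{lemma}\label{l:phi}
Let $a$ be admissible and $b=\max\{0,2a-2\}$. There is a polynomial $P(x,t)$ such that
\begin{equation}\label{phiP}
\|\phi-P\|_{2,\rho}\lesssim\rho^b .
\end{equation}
\end{lemma}

\begin{proof}
For $b=0$ take $P=0$. Suppose that \eqref{phiP} holds for some exponent $b\ge0$. Choose a polynomial $P_1$ with $(\pp_t-\Delta)P_1=P^5$. Then
\[
(\pp_t-\Delta)(u-P_1)=(\phi^5-P^5)+(u^5-\phi^5).
\]
Since $\phi$ is bounded, $\|\phi^5-P^5\|_{2,\rho}\lesssim\rho^b$ and $\|u^5-\phi^5\|_{L^1(B_1)}\lesssim\int_{B_1}(U^5+U)\lesssim q$.

The heat semigroup has norm $O(t^{-3/4})$ from $L^1$ to $L^2$. So the Duhamel integrals in Lemma \ref{l:outer} are $O(\rho^{b+2}+\rho^{2a-1})$ in the norm $\|\cdot\|_{2,\rho}$. Also $\|U\|_{2,\rho}\lesssim\rho^{2a-1}$. Hence \eqref{phiP} holds, with a new polynomial, for every positive non-integer exponent not exceeding $\min\{b+2,2a-1\}$. Finitely many steps prove the lemma.
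\end{proof}

\subsection{A Neumann problem on the half line}

Let $\overline f(r,t)$ denote the mean of $f(\cdot,t)$ over the sphere $|x-\xi(t)|=r$, and set
\[
V(r,t)=q(t)+r\,\overline\phi(r,t).
\]

\begin{lemma}\label{l:V}
Let $a$ be admissible, and let \eqref{phiP} hold for some $b\ge0$ and some polynomial $P$. Let $0<b'\le\min\{b+3,2a+\frac12\}$, $b'\notin\Z$. Then
\begin{equation}\label{Vexp}
V=\Pi+\sum_jc_j\mathcal H_j+O\big((r+\sqrt s)^{b'}\big),
\end{equation}
where the sum is finite and $\Pi$ is a polynomial with $\Pi(0,t)=0$. If $P=0$, then $\Pi=0$.
\end{lemma}

\begin{proof}
We have $(r\overline u)_t-(r\overline u)_{rr}=r\,\overline{u^5}+r\,\dot\xi\cdot\overline{\nabla u}$ and $\overline{\nabla U}=0$. Regarding $U$ as a function of $(r,t)$, we obtain
\begin{equation}\label{reduced}
\begin{cases}
V_t-V_{rr}=\pp_t(q-rU)+r\,\overline{(u^5-U^5-\phi^5)}+r\,\dot\xi\cdot\overline{\nabla\phi}+r\,\overline{\phi^5},\quad r>0,\\[2pt]
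V(0,t)=q(t),\qquad V_r(0,t)=\phi(\xi(t),t)=O(q).
\end{cases}
\end{equation}

The first two terms on the right are $O(q)$ in $L^1(0,1)$. Indeed, $q-rU=q\,\omega(r/\mu)$ with $\omega(y)=1-y/\jy$, so $\|\pp_t(q-rU)\|_{L^1}\lesssim q|\dot\mu|$. Also, by \eqref{bounds},
\[
\int_0^1r\,\overline{\big(U^4|\phi|+U\phi^4\big)}\,dr\lesssim\int_0^1r\big(U^4(\mu+r)^{1/2}+U\big)\,dr\lesssim q.
\]

For the other two terms we use $\|r\overline f\|_{L^2(0,\rho)}\lesssim\|f\|_{L^2(B_\rho(\xi))}$. The third term is $O(q\beta)$ in $L^2(0,1)$. Let $\Pi_0(r,t)$ be $r$ times the mean of $P^5$ over $|x|=r$. It is a polynomial, and by \eqref{phiP} and \eqref{xi},
\[
\|r\,\overline{\phi^5}-\Pi_0\|_{L^2(0,\rho)}\lesssim\rho^{b+\frac32}+\rho^{2a+\frac52}\qquad\text{for }s<\rho^2 .
\]
Let $\mathcal I$ denote double integration in $r$ from $0$. The finite sum $\Pi=-\sum_{j\ge0}\mathcal I^{j+1}\pp_t^j\Pi_0$ solves $\Pi_t-\Pi_{rr}=\Pi_0$, with $\Pi=\Pi_r=0$ at $r=0$.

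The even extension $f$ of $V-\Pi$ therefore solves $f_t-f_{rr}=F_1+F_2$. Here $F_1(\cdot,t)$ is a measure of total variation $O(q)$, which includes $-2V_r(0,t)\delta_0$, and
\[
\|F_2(\cdot,t)\|_{L^2(-\rho,\rho)}\lesssim\rho^{2a}\beta(t)+\rho^{b+\frac32}\qquad\text{for }s<\rho^2.
\]
The one dimensional heat kernel is $O(t^{-1/2})$ in $L^\infty$ and $O(t^{-1/4})$ in $L^2$. Since $\beta\in L^2$, the Duhamel integrals in Lemma \ref{l:outer} are bounded pointwise by $C(\rho^{2a+1}+\rho^{2a+1/2}+\rho^{b+3})$. Apply that lemma with $d=1$ and $p=\infty$. An even polynomial solution of the heat equation is determined by its values at $r=0$, so it is a combination of the $\mathcal H_j$.
\end{proof}

\subsection{Quantization of the rate}

\begin{prop}\label{p:dich}
Either \eqref{qlaw} holds for some integer $k\ge1$ and some $\ell>0$, or $q$ is flat. In case \textup{(R)}, the first alternative implies \eqref{profile}, and the second implies $\|u\|_{2,\rho}=O(\rho^b)$ for every $b$.
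\end{prop}

\begin{proof}
Use Lemmas \ref{l:phi} and \ref{l:V}, and put $r=0$ in \eqref{Vexp}. For admissible $a$ with $2a+\frac12\notin\Z$ we obtain
\begin{equation}\label{qpoly}
q=\sum_jc_js^j+O(s^{a+\frac14}).
\end{equation}
Suppose that $q$ is not flat, and let $k\in[\frac12,\infty)$ be the supremum of the admissible exponents. Apply \eqref{qpoly} with $a>k-\frac14$. The error is $O(s^{k+\delta})$ for some $\delta>0$. By the definition of $k$, the polynomial is nonzero and its lowest term has degree exactly $k$. So $k$ is a positive integer, and the coefficient $\ell$ of that term is positive. Now $a=k$ is admissible, and \eqref{qpoly} gives \eqref{qlaw}.

In case (R) we have $\phi=(V-q)/r$. Let $a$ be admissible and suppose that $\|\phi\|_{2,\rho}\lesssim\rho^b$. Apply Lemma \ref{l:V} with $P=0$. Setting $r=0$ shows that $c_j=0$ for $2j<\min\{b',2a\}$. Hence $\|\phi\|_{2,\rho}\lesssim\rho^{\min\{b',2a\}-1}$. Starting from $b=0$, we reach $\|\phi\|_{2,\rho}\lesssim\rho^{2a-1}$ in finitely many steps. This proves the claim for flat $q$. Otherwise, Lemma \ref{l:V} with $a=k$, $b=2k-1$, $P=0$ and $b'=2k+\frac12$ gives \eqref{profile}.
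\end{proof}

\section{Radial case: proof of Theorem \ref{teo1}}\label{s:rad}

Let $u$ be as in Theorem \ref{teo1}. For $x_0\in\R^3$ we use the self-similar variables
\[
\Phi_{x_0}(y,\tau)=s^{1/4}u(x_0+\sqrt s\,y,t),\qquad\tau=-\log s,
\]
and we write $\Phi=\Phi_0$. These functions solve $\Phi_\tau=\Delta\Phi-\frac12y\cdot\nabla\Phi-\frac14\Phi+\Phi^5$. In this section $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\varrho\,dy)$, where $\varrho=e^{-|y|^2/4}$.

\subsection{Localization}

The next proof uses the energy method and the nondegeneracy argument of Giga and Kohn \cite{gk2,gk3}. As in \cite{mm}, it exploits that a radial solution is one dimensional away from the origin.

\begin{lemma}\label{l:loc}
For $t$ close to $T$ we have $|u|\lesssim s^{-1/4}$ in $\{|x|\ge\sqrt s\}$. There is $r_0>0$ such that $\tilde u=\eta(x/r_0)\,u$ satisfies the assumptions of Section \ref{s:first}, case \textup{(R)}.
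\end{lemma}

\begin{proof}
\emph{Step 1. Estimates away from the origin.} The energy
\[
E_{x_0}(\tau)=\int\big(\tfrac12|\nabla\Phi_{x_0}|^2+\tfrac18\Phi_{x_0}^2-\tfrac16\Phi_{x_0}^6\big)\varrho\,dy
\]
is bounded above at $t=T/2$, uniformly in $x_0$. It satisfies
\[
E_{x_0}'=-\|\pp_\tau\Phi_{x_0}\|^2,\qquad\frac12\frac d{d\tau}\|\Phi_{x_0}\|^2=-2E_{x_0}+\frac23\int\Phi_{x_0}^6\varrho .
\]
Since $\Phi_{x_0}$ exists for all $\tau$, these identities force $0\le\|\Phi_{x_0}\|^6\lesssim E_{x_0}$. Consequently
\begin{equation}\label{GK}
\int_\tau^\infty\|\pp_\tau\Phi_{x_0}\|^2\le E_{x_0}(\tau),\qquad\int\big(|\nabla\Phi_{x_0}|^2+\Phi_{x_0}^6\big)\varrho\lesssim E_{x_0}+E_{x_0}^{1/6}\|\pp_\tau\Phi_{x_0}\| .
\end{equation}

Let $0<\delta\le1$ and $|x_0|\ge\delta\sqrt s$, and rescale to $s=1$. Then \eqref{GK} bounds $u$, $\nabla u$ and $u_t$ in $L^2(B_{\delta/2}(x_0)\times(t-\frac12,t))$. As a function of $(r,t)$, $u$ is thus bounded in $H^1$, and hence in $L^{20}$, on a rectangle whose sides depend only on $\delta$. So $u^5$ is bounded in $L^4$, and interior estimates for the heat equation give
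\begin{equation}\label{away}
s^{1/4}|u(x_0,t)|\le\omega_\delta\big(E_{x_0}(\tau-1)\big)\qquad\text{for }|x_0|\ge\delta\sqrt s .
\end{equation}
Here $\omega_\delta$ is nondecreasing and $\omega_\delta(0+)=0$. This proves the first assertion. By parabolic regularity, $\Phi$ and its spatial derivatives are bounded in $\{|y|\ge\delta\}$ for every $\delta>0$.

\emph{Step 2. $\Phi\to0$ in $C^1_{\rm loc}(\R^3\setminus\{0\})$ as $\tau\to\infty$.} Call $\tau$ \emph{good} if $\|\Phi_\tau\|\le1$. For each $\epsilon>0$, every interval of length $\epsilon$ that is far enough out contains a good time. At good times, $\Phi$ is bounded in $H^1(B_1)$ by \eqref{GK}, and $\Delta\Phi+\Phi^5$ is bounded in $L^2(B_1)$. Lemma \ref{l:ode} gives
\begin{equation}\label{good}
|\pm\Phi-U_{\nu,0}|\lesssim|y|^{1/2}\quad\text{in }B_1,\qquad\text{where }U_{\nu,0}(0)=|\Phi(0,\tau)| .
\end{equation}

By \eqref{GK}, every limit point of $\Phi(\cdot,\tau)$ is a steady state in $\R^3\setminus\{0\}$ and is also a limit along good times. By \eqref{good} it is bounded, so it is a steady state in $\R^3$. The only bounded steady states are $0$ and $\pm4^{-1/4}$ \cite[Theorem 1]{gk1}. The set of limit points is connected, so the limit exists.

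Suppose that $\Phi(0,\tau)$ were bounded along good times. Then so would be $\|\Phi\|_\infty$, by \eqref{good} and Step 1. Comparison with the ODE would bound $\|\Phi\|_\infty$ at all large times, and the blow-up would be of type I. Hence $\nu\to0$ along some sequence of good times, and \eqref{good} shows that the limit is $0$.

\emph{Step 3. A Hardy type bound.} Fix a large $R$. For small $|x_0|$, choose a good time with $R\le|x_0|e^{\tau/2}\le2R$. By Steps 1 and 2, at this time
\[
E_{x_0}\le Ce^{-(R-1)^2/4}+o(1)\qquad\text{as }x_0\to0.
\]
For $s\le|x_0|^2/(12R^2)$ we use \eqref{away} with $\delta=1$, and for the remaining $s\le|x_0|^2$ we use Step 2. It follows that for every $\epsilon>0$ there is $r_1>0$ with
\begin{equation}\label{small}
|u|\le\epsilon s^{-1/4}\qquad\text{for }\sqrt s\le|x|\le r_1 .
\end{equation}

Let $0<|x_0|\le r_1/2$ and rescale to $|x_0|=1$. By \eqref{small}, $s^{\epsilon^4}|u|$ is a subsolution of the heat equation in $B_{1/2}(x_0)\times\{s<\frac14\}$, and its $L^2$ norm there is $O(\epsilon)$. The local maximum principle gives $|u|\lesssim\epsilon s^{-\epsilon^4}$ in a smaller cylinder. There $u^4\le s^{-1/2}$ if $\epsilon$ is small, so $e^{2\sqrt s}|u|$ is a subsolution. A second application gives $|u|\lesssim\epsilon$ in a still smaller fixed cylinder. We scale back, combine this with \eqref{small}, and fix $\epsilon$ small. With $r_0=r_1/6$,
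\begin{equation}\label{hardy}
u^4\le\frac1{4|x|^2}\qquad\text{for }\sqrt s\le|x|\le3r_0 .
\end{equation}

\emph{Step 4. Finite dissipation.} By \eqref{hardy}, all derivatives of $u$ are bounded in $\{r_0\le|x|\le2r_0\}$ up to time $T$. So $\tilde u$ solves the equation in \eqref{forced} with $g$ as in (R). It is unbounded, because the blow-up is of type II.

At good times, \eqref{GK}, \eqref{hardy} and Hardy's inequality give $\int\tilde u^6\le C+\|\nabla\tilde u\|_2^2$. Thus the energy $\int(\frac12|\nabla\tilde u|^2-\frac16\tilde u^6)$ is bounded below along a sequence of times tending to $T$. Its derivative is at most $-\frac12\|\tilde u_t\|_2^2+C$. Hence $\int^T\|\tilde u_t\|_2^2\,dt<\infty$.
\end{proof}

\subsection{Exclusion of flat rates}

We apply Propositions \ref{p:ut} and \ref{p:dich} to $\tilde u$. After a change of sign, $u=U+\phi$ in $B_{r_0}$.

\begin{lemma}\label{l:flatR}
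The function $q$ is not flat.
\end{lemma}

\begin{proof}
Suppose that it is, and let $M(\tau)=\|\Phi\|^2=s^{-1}\int u^2e^{-|x|^2/4s}dx$. Split this integral at $|x|=s^{1/4}$. Proposition \ref{p:dich} and Lemma \ref{l:loc} give
\begin{equation}\label{Mflat}
M=O(e^{-b\tau})\qquad\text{for every }b .
\end{equation}
On the other hand, \eqref{bounds} gives $u\ge U/2$ for $\mu\le|x|\le c\mu^{1/3}$, with $c$ small. Hence $M\gtrsim\mu^{4/3}$. Define
\begin{gather*}
f=\Phi^5\mathbf 1_{\{|y|>1\}},\qquad\mathcal R=\frac23\Big(\int_{B_1}\Phi^6\varrho-S\Big),\\
\mathcal E=\int\Big(|\nabla\Phi|^2+\frac14\Phi^2\Big)\varrho-\frac13\int_{B_1}\Phi^6\varrho-\frac23S .
\end{gather*}
The equation for $\Phi$ gives
\begin{equation}\label{ident}
\mathcal E'=-2\langle\Phi_\tau-f,\Phi_\tau\rangle,\qquad\mathcal E=\mathcal R-\langle\Phi_\tau-f,\Phi\rangle .
\end{equation}
We have $\Phi^4\lesssim1$ for $|y|\ge1$, and $\Phi^4\lesssim s$ for $1\le|y|\le r_0/\sqrt s$. Therefore
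\begin{equation}\label{fbound}
\|f\|^2\lesssim\min\{M,\ s^2M+e^{-r_0^2/8s}\}.
\end{equation}

To estimate $\mathcal R=\frac23(\int u^6\chi\,dx-S)$, where $\chi=\mathbf 1_{\{|x|<\sqrt s\}}e^{-|x|^2/4s}$, we use
\[
|u^6-U^6-6U^5\phi|\lesssim U^4\phi^2+u^2\phi^4,\qquad0\le1-\chi\le\min\{|x|^2/s,\ |x|/\sqrt s\}.
\]
By \eqref{bounds},
\[
\int(1-\chi)\big(U^6+U^5|\phi|\big)+\int U^4\phi^2\lesssim\frac{\mu^{3/2}}s,\qquad\int u^2\phi^4\chi\lesssim s^2M .
\]
With \eqref{beta}, this gives $|\mathcal R|\lesssim\mu^{3/2}(\beta+s^{-1})+s^2M$. Since $M\gtrsim\mu^{4/3}$ and $\mu$ is flat,
\[
\gamma:=|\mathcal R|/M\lesssim s\beta,\qquad\text{so}\qquad\int^\infty(\gamma+\gamma^2)\,d\tau<\infty .
\]

Let $N=\mathcal E/M$. By \eqref{ident} and \eqref{fbound}, $M'/M=-2N+O(1+\gamma)$. With $Y=\Phi_\tau-f/2$, the identities \eqref{ident} also give
\[
M^2N'=-2\|Y\|^2M+2\langle Y,\Phi\rangle^2+\tfrac12\|f\|^2M-\tfrac12\langle f,\Phi\rangle^2-\mathcal RM' .
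\]
By the Cauchy--Schwarz inequality,
\[
N'\le\frac{\|f\|^2}{2M}+C\gamma\,(|N|+1+\gamma).
\]
We apply Gronwall's inequality to the positive part of $N$ twice. The first bound in \eqref{fbound} gives $N\lesssim\tau$, and so $M\gtrsim e^{-C\tau^2}$. The second bound then shows that $\|f\|^2/M$ is integrable. Hence $N\le C$ and $M\gtrsim e^{-C\tau}$, which contradicts \eqref{Mflat}.
\end{proof}

\subsection{Proof of Theorem \ref{teo1}}

Proposition \ref{p:dich} and Lemma \ref{l:flatR} give \eqref{qlaw} and \eqref{profile}. In $B_{r_0}$ the function $u-U$ is bounded and $\max U=\sqrt3/q$. Outside $B_{r_0}$ we have $|u|\lesssim s^{-1/4}$. This proves \eqref{law}. The formula for $u(x,T)$ follows by letting $t\to T$ in \eqref{profile}. \qed

\section{Nonradial case: proof of Theorem \ref{teo2}}\label{s:non}

We are in case (N), so Propositions \ref{p:ut} and \ref{p:dich} apply. It remains to show that $q$ is not flat.

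\subsection{The flow in complex time}

For $\psi$ in the complexification of $X$, let $\Psi(z)$ solve $\Psi'=\Delta\Psi+\Psi^5$ with $\Psi(0)=\psi$. Put
\[
G(z,\psi)=\Psi(z)|_{x=0},\qquad G_n(s,\psi)=\frac{(-1)^n}{n!}\,\pp_z^nG(s,\psi),
\]
and let $D$ denote differentiation in $\psi$. The following lemma is proved in the Appendix.

\begin{lemma}\label{l:complex}
Given $C_0$, there are $s_0\in(0,1)$ and $c>0$ with the following properties. The function $\Psi$ is bounded in $X$ and holomorphic in $(z,\psi)$ for $\operatorname{Re}z>0$, $|z|<2s_0$ and $\|\psi\|_X<C_0$. For real $\psi$, $0<s\le s_0$ and $n\ge2$, there is a function $\Gamma_n=\Gamma_n(x;s,\psi)$ such that $DG_n[h]=\int\Gamma_nh\,dx$ for $h\in H^2$. With constants independent of $n$,
\begin{gather}
|G_n|+\|\Gamma_n\|_{C^{1/4}}+\|\pp_s\Gamma_n\|_\infty\lesssim n^4s^{-n-4},\label{Gup}\\
|D^2G_n[h_1,h_2]|\lesssim n^4s^{-n-4}\|h_1\|_1\|h_2\|_2\qquad(h_1,h_2\in H^2),\label{G2}\\
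\Gamma_n(0)\ge c\,s^{-n}.\label{Glow}
\end{gather}
\end{lemma}

\subsection{Exclusion of flat rates}

\begin{lemma}\label{l:flatN}
The function $q$ is not flat.
\end{lemma}

\begin{proof}
Suppose that it is, and let $m(s)=\sup_{T-s\le t'<T}q(t')$. This function is positive, continuous and nondecreasing, and it is $O(s^a)$ for every $a$. By \eqref{beta}, $|\xi|\lesssim m$.

\emph{Step 1. The regular part.} Let
\[
\sigma=q^{1/2},\qquad\eta_\sigma=\eta\Big(\frac{x-\xi}\sigma\Big),\qquad\Theta=\eta_\sigma U,\qquad\psi=u-\Theta=\phi+(1-\eta_\sigma)U .
\]
By \eqref{bounds}, $|\Theta_t|\lesssim\mu^{-1}U\mathbf 1_{B_{2\sigma}(\xi)}$. Direct computation then gives
\begin{equation}\label{Theta}
\|\psi\|_X\lesssim1,\qquad\|\Theta\|_1\lesssim q^2,\qquad\|\Theta\|_2\lesssim q^{5/4},\qquad\|\psi_t\|_2\lesssim q^{-3/4}.
\end{equation}
We have $\psi_t-\Delta\psi-\psi^5=J-\Theta_t$, where
\[
J=\big(\Delta\Theta+\eta_\sigma U^5\big)+\big(u^5-\psi^5-\eta_\sigma U^5\big)
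\]
is supported in $B_{2\sigma}(\xi)$. The first bracket equals $2\nabla\eta_\sigma\cdot\nabla U+U\Delta\eta_\sigma$. It is $O(q)$ in $L^1$, and its integral is $\int\eta_\sigma U^5=4\pi q+O(q^4)$. The second bracket is $O(U^4+1)$ pointwise, hence $O(q^{3/2})$ in $L^1$. Thus
\begin{equation}\label{J}
\|J\|_1\lesssim q,\qquad\int J=4\pi q+O(q^{3/2}).
\end{equation}

\emph{Step 2. An almost monotone quantity.} Take $s_0$ from Lemma \ref{l:complex}, so small that $T-s_0\ge t_0$. Define
\[
I_n(t)=G_n(s,\psi(t))+DG_n(s,\psi(t))[\Theta(t)] .
\]
The semigroup property of the flow gives $\pp_sG_n=DG_n[\Delta\psi+\psi^5]$. Therefore
\[
\dot I_n=\int\Gamma_nJ-\int\pp_s\Gamma_n\,\Theta+D^2G_n[\Theta,\psi_t].
\]
On the support of $J$ we have $|x|\lesssim m^{1/2}$. So \eqref{Gup}, \eqref{G2}, \eqref{Theta} and \eqref{J} yield
\[
\dot I_n=4\pi q\,\Gamma_n(0)+O\big(q\,m^{1/8}n^4s^{-n-4}\big).
\]
Since $m^{1/16}\lesssim s^4$, \eqref{Glow} gives, with constants independent of $n$,
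\begin{equation}\label{mono}
\dot I_n\ge q\,s^{-n}\big(c-Cn^4m(s)^{1/16}\big).
\end{equation}

\emph{Step 3. For fixed $n$, $I_n(t)\to0$ as $t\to T$.} The second term of $I_n$ tends to zero by \eqref{Gup}, \eqref{Theta} and flatness. For the first, fix $t$ and let $\Psi$ start from $\psi(t)$. For $t\le t'<T$ put $d(t')=\Psi(t'-t)-u(t')$. Then $d(t)=-\Theta(t)$ and
\[
\pp_{t'}d-\Delta d=(\Psi^5-\psi^5)+(\psi^5-u^5),\qquad|\Psi^5-\psi^5|\lesssim|d|+\Theta,\qquad\|\psi^5-u^5\|_1\lesssim q .
\]
Duhamel's formula and Gronwall's inequality give $\|d(t')\|_2\lesssim m(s)$. The function $\Psi(t'-t)-\psi(t')=d+\Theta$ is bounded in $X$ and is $O(m)$ in $L^2$. By interpolation it is $O(m^{1/4})$ in $L^\infty$. Also, by \eqref{bounds},
\[
|\psi(0,t')|\lesssim(\mu+|\xi|)^{1/2}+q/\sigma\lesssim m^{1/2}.
\]
Hence $|G(z,\psi(t))|\lesssim m(s)^{1/4}$ for real $z\in(0,s)$. Cauchy's estimate gives $|\pp_z^{n+1}G|\le C_ns^{-n-1}$ on $[s/2,s]$. Interpolating between these two bounds,
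\[
|G_n(s,\psi(t))|\le C_ns^{-n}m(s)^{\frac1{4(n+1)}}\longrightarrow0 .
\]

\emph{Step 4. Conclusion.} For large $n$ let $s_n=\max\{s:m(s)\le n^{-80}\}<s_0$. By \eqref{mono}, $\dot I_n\ge\frac c2qs^{-n}$ for $s\le s_n$, and $\dot I_n\ge-Cn^4s_n^{-n}$ for $s_n\le s\le s_0$. Also $|I_n(T-s_0)|\lesssim n^4s_0^{-n}$. Integrating up to $T$ and using Step 3,
\[
\int_0^{s_n}q\,s^{-n}\,ds\lesssim n^4s_n^{-n}.
\]
Since $\mu$ is Lipschitz, $q\ge q(t')/2$ on an interval $[t',t'+c'q(t')^2]\subset[t',T)$, with $c'>0$ fixed. Thus $m(s)^3\lesssim\int_0^sq$. With $\vartheta=1-n^{-1/2}$ we obtain
\[
m(\vartheta s_n)^3\lesssim(\vartheta s_n)^n\int_0^{s_n}q\,s^{-n}ds\lesssim n^4e^{-\sqrt n}.
\]
For large $n$ this gives $m(\vartheta s_n)\le(2n)^{-80}$, that is, $s_{2n}\ge(1-n^{-1/2})s_n$. The product $\prod_j(1-(2^jn)^{-1/2})$ is positive, so $s_{2^jn}\ge s_*>0$ for all $j$. Then $m(s_*)=0$, which is a contradiction.
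\end{proof}

\subsection{Proof of Theorem \ref{teo2}}

Proposition \ref{p:dich} and Lemma \ref{l:flatN} give \eqref{qlaw}. Since $u-U$ is bounded, \eqref{law} follows, and the estimate for $\xi$ is \eqref{xi}. Finally, suppose that $u_0$ does not change sign. Then $|u|\ge e^{t\Delta}|u_0|\ge c>0$ in $B_1\times[T/2,T)$. But \eqref{bounds} gives $\limsup_{t\to T}|u(x,t)|\lesssim|x|^{1/2}$ for $x\ne0$, a contradiction. \qed

\appendix
\section{Proofs of technical lemmas}

\begin{proof}[Proof of Lemma \ref{l:inner}]
(a) By the Sobolev and Morrey inequalities, $|\phi(y)-\phi(0)|\lesssim|y|^{1/2}\|\nabla^2\phi\|_2$. So the left side of \eqref{coer} is bounded by $C(\|L\phi\|_2+\|w^4\phi\|_2+|\phi(0)|)$.

If \eqref{coer} fails, there are $\phi_n$ for which the left side equals $1$ and $\|L\phi_n\|_2\to0$. A subsequence converges locally uniformly to some $\phi$, and $w^4\phi_n\to w^4\phi$ in $L^2$. Hence $\phi\ne0$, $L\phi=0$ and $|\phi|\lesssim\jy^{1/2}$.

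By Liouville's theorem, $\phi$ is a constant plus the Newtonian potential of $5w^4\phi$. This potential is $O(\jy^{-1})$ and lies in $\dot H^1$. The spherical mean of $\phi$ is a smooth radial solution, hence a multiple of $Z_0$, so the constant is zero. Thus $\phi$ is a combination of the $Z_j$, and the orthogonality conditions give $\phi=0$, a contradiction.

(b) The form $Q$ is a compact perturbation of $\|\nabla v\|_2^2$. So we can write $v=\sum_{j=0}^3b_jZ_j+v^\perp$ with $\|\nabla v^\perp\|_2^2\lesssim Q(v)$. By Hardy's inequality, $\||y|^{-1}v^\perp\|_2^2\lesssim Q(v)$. The $Z_j$ are mutually orthogonal in $L^2(B_R)$. Also $\|Z_0\|_{L^2(B_R)}^2\sim R$, and for $j\ge1$, $\|Z_j\|_{L^2(B_R)}\sim1$ and $|Z_j|\lesssim\jy^{-2}$. Testing with $Z_j\mathbf 1_{B_R}$ gives
\begin{align*}
R\,|b_0|&\lesssim R^{1/2}\|v\|_2+R^{3/2}Q(v)^{1/2},\\
|b_j|&\lesssim\Big|\int vZ_j\Big|+R^{-1/2}\|v\|_2+R^{1/2}Q(v)^{1/2}\qquad(j\ge1).
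\end{align*}
Since $\int\jy^{-5/2}Z_j^2<\infty$ for all $j$, \eqref{trace} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:outer}]
Let $\rho_j=2^{-j}\rho_0$, $h_0=f-f_{\rho_0}$, and $h_j=f_{\rho_{j-1}}-f_{\rho_j}$ for $j\ge1$. Then $h_j$ solves the heat equation in $\CC_{\rho_j}$, and $\|h_j\|_{p,\rho_j}\lesssim\rho_j^b$. Its derivatives of parabolic order $i$ are therefore $O(\rho_j^{b-i})$ in $\CC_{\rho_{j+1}}$.

Let $P_j$ be the Taylor polynomial of $h_j$ at $(0,T)$ of parabolic degree $m=\lfloor b\rfloor$. Each $P_j$ solves the heat equation, and $P=\sum_jP_j$ converges. In $\CC_{\rho_{J+1}}$ we have
\[
|f-P|\le|f_{\rho_J}|+\sum_{j\le J}|h_j-P_j|+\sum_{j>J}|P_j|
\lesssim|f_{\rho_J}|+\sum_{j\le J}\rho_j^{b-m-1}\rho_J^{m+1}+\sum_{j>J}\sum_{i\le m}\rho_j^{b-i}\rho_J^i .
\]
Both sums are $O(\rho_J^b)$ because $m<b<m+1$. The construction preserves evenness.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:complex}]
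For $\operatorname{Re}z>0$ the operators $e^{z\Delta}$ are uniformly bounded on the algebra $X$ and holomorphic in $z$. Picard iteration for
\[
\Psi(z)=e^{z\Delta}\psi+z\int_0^1e^{(1-\lambda)z\Delta}\Psi(\lambda z)^5\,d\lambda
\]
proves the first assertion.

Put $\zeta=\operatorname{Re}z$. By Plancherel's theorem, $e^{z\Delta}$ maps $L^2$ to $L^2$, $L^\infty$ and $C^{1/4}$ with norms $O(1)$, $O(\zeta^{-3/4})$ and $O(\zeta^{-7/8})$. Let $\UU(z_2,z_1)$ be the propagator of $\pp_z-\Delta-5\Psi^4$ along the segment $[0,z]$. The potential is bounded and the exponents $\frac34$, $\frac78$ are less than $1$. So, by Duhamel's formula, $\UU(z_2,z_1)$ and its transpose obey the same bounds, with $\zeta$ replaced by $\operatorname{Re}(z_2-z_1)$. By duality and composition, $\UU$ maps $L^1$ to $L^2$ and $L^\infty$ with exponents $\frac34$ and $\frac32$.

We have $DG(z,\psi)[h]=\int\Gamma(z)h$, where $\Gamma(z)=\UU(z,0)^{\top}\delta_0$. Splitting the segment at $z/2$ gives $\|\Gamma(z)\|_{C^{1/4}}\lesssim\zeta^{-13/8}$. Since $\Gamma$ is weakly holomorphic in $z$, its pointwise values are holomorphic. Next,
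\[
D^2G[h_1,h_2]=20z\int_0^1\UU(z,\lambda z)\big[\Psi^3\cdot\UU(\lambda z,0)h_1\cdot\UU(\lambda z,0)h_2\big](0)\,d\lambda .
\]
Estimate the bracket in $L^1$ for $\lambda\le\frac12$ and in $L^2$ for $\lambda\ge\frac12$. This gives $|D^2G[h_1,h_2]|\lesssim\zeta^{-9/4}\|h_1\|_1\|h_2\|_2$. Finally, Duhamel's formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{diag}
\big|\Gamma(z)(0)-(4\pi z)^{-3/2}\big|\lesssim|z|\int_0^1\big((1-\lambda)\zeta\big)^{-3/4}(\lambda\zeta)^{-3/4}d\lambda\lesssim|z|\,\zeta^{-3/2}.
\end{equation}

We now apply Cauchy's formula on the circle $z=s-s(1-\frac1n)e^{i\vartheta}$, $|\vartheta|\le\pi$. On it,
\[
|z-s|^{-n}\le4s^{-n},\qquad\zeta\gtrsim s\big(\tfrac1n+\vartheta^2\big),\qquad|z|\lesssim s\big(\tfrac1n+|\vartheta|\big).
\]
With $\Gamma_n=\frac{(-1)^n}{n!}\pp_z^n\Gamma(s)$ and $\pp_s\Gamma_n=-(n+1)\Gamma_{n+1}$, the bounds \eqref{Gup} and \eqref{G2} follow.

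The term $(4\pi z)^{-3/2}$ contributes to $\Gamma_n(0)$ the amount
\[
(4\pi)^{-3/2}s^{-n-\frac32}\prod_{j=1}^n\Big(1+\frac1{2j}\Big)\ge(4\pi)^{-3/2}\sqrt n\;s^{-n-\frac32}.
\]
By \eqref{diag}, the remainder contributes at most
\[
Cs^{-n-\frac12}\int_{-\pi}^\pi\frac{\frac1n+|\vartheta|}{(\frac1n+\vartheta^2)^{3/2}}\,d\vartheta\lesssim\sqrt n\;s^{-n-\frac12}.
\]
For real $\psi$ the number $\Gamma_n(0)$ is real. So \eqref{Glow} holds for all $n\ge2$ once $s_0$ is small.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ar} S. Aryan, Soliton resolution for the energy-critical nonlinear heat equation in the radial case, arXiv:2405.06005.
\bibitem{be} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991), 18--24.
\bibitem{cgs} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989), 271--297.
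\bibitem{cmr} C. Collot, F. Merle, P. Rapha\"el, Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions, Comm. Math. Phys. 352 (2017), 215--285.
\bibitem{dmw} M. del Pino, M. Musso, J. Wei, Type II blow-up in the 5-dimensional energy critical heat equation, arXiv:1808.10637.
\bibitem{dmwzz} M. del Pino, M. Musso, J. Wei, Q. Zhang, Y. Zhou, Type II finite time blow-up for the three dimensional energy critical heat equation, arXiv:2002.05765.
\bibitem{fhv} S. Filippas, M. A. Herrero, J. J. L. Vel\'azquez, Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity, Proc. R. Soc. Lond. A 456 (2000), 2957--2982.
\bibitem{gk1} Y. Giga, R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, Comm. Pure Appl. Math. 38 (1985), 297--319.
\bibitem{gk2} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987), 1--40.
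\bibitem{gk3} Y. Giga, R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, Comm. Pure Appl. Math. 42 (1989), 845--884.
\bibitem{gms} Y. Giga, S. Matsui, S. Sasayama, Blow up rate for semilinear heat equations with subcritical nonlinearity, Indiana Univ. Math. J. 53 (2004), 483--514.
\bibitem{ha1} J. Harada, A higher speed type II blowup for the five dimensional energy critical heat equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), 309--341.
\bibitem{ha2} J. Harada, A type II blowup for the six dimensional energy critical heat equation, Ann. PDE 6 (2020).
\bibitem{hv} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris S\'er. I 319 (1994), 141--145.
\bibitem{jk} U. Jeong, T. Kim, Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6, arXiv:2609.27683.
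\bibitem{km} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation, arXiv:2404.04247.
\bibitem{km2} K. Kim, F. Merle, Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation, arXiv:2601.12517.
\bibitem{k} T. Kim, No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions, arXiv:2608.22447.
\bibitem{mm} H. Matano, F. Merle, On nonexistence of type II blowup for a supercritical nonlinear heat equation, Comm. Pure Appl. Math. 57 (2004), 1494--1541.
\bibitem{mi} N. Mizoguchi, Rate of type II blowup for a semilinear heat equation, Math. Ann. 339 (2007), 839--877.
\bibitem{po} C.-C. Poon, Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996), 521--539.
\bibitem{sc} R. Schweyer, Type II blow-up for the four dimensional energy critical semi linear heat equation, J. Funct. Anal. 263 (2012), 3922--3983.
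\bibitem{ww} K. Wang, J. Wei, Refined blowup analysis and nonexistence of type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.
\end{thebibliography}
\end{document}
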